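\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ah}{\widehat{A}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\title{Symplectic Calabi--Yau manifolds of unbounded index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{The flat model}

A representation of the fundamental group of a closed oriented surface
$\Sigma$ in $\Sp(2r,\Z)$ defines a flat symplectic vector bundle
$V\to\Sigma$ with a lattice in each fibre, and so a bundle of tori
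$\pi\colon M\to\Sigma$. The linear symplectic forms on the fibres fit
together into a closed two-form $\eta$, the \emph{flat form}, and
$\eta+\pi^*\sigma$ is symplectic for every area form $\sigma$ on $\Sigma$;
compare \cite{Th}. Since $TM\cong\pi^*(T\Sigma\oplus V)$, we have
\[
c_1(M)=\bigl(\chi(\Sigma)+\deg V\bigr)\,[F],
\]
where $[F]$ is Poincar\'e dual to a fibre. For a holomorphic family of
polarised abelian varieties $\deg V\le0$. Symplectically, however, we are
free to reverse the orientation of $\Sigma$. This changes the sign of
$\deg V$ and leaves $\chi(\Sigma)$ alone, and it can make $c_1$ a large
\emph{positive} multiple of the fibre. Flat torus bundles with arithmetic
monodromy were recently used by Wu \cite{Wu} to build aspherical symplectic
$2n$-manifolds with $c_1\cdot[\omega]^{n-1}>0$. We shall spend this
positivity on singular fibres until $c_1$ vanishes, and then replace the tori
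by $K3$ surfaces by resolving quotient singularities.

By a \emph{symplectic Calabi--Yau manifold} we mean a closed connected
symplectic manifold $X$ with $c_1(X)=0\in H^2(X;\Z)$. Such a manifold is
spin, and its Todd genus equals the index $\Ah(X)$ of the Dirac operator. If
$X$ is K\"ahler of complex dimension $n$, the index is
$\chi(\mathcal{O}_X)$, and the Beauville--Bogomolov decomposition \cite{Be}
gives
\begin{equation}\label{bound}
0\ \le\ \Ah(X)\ \le\ 2^{n/2}.
\end{equation}
In real dimension four, (\ref{bound}) holds for \emph{all} symplectic
Calabi--Yau manifolds. This is a theorem of Morgan and Szab\'o \cite{MS} in
the simply connected case, and of Bauer \cite{Ba} and Li \cite{Li} in
general. It implies bounds on the Betti numbers, and Li asked whether the
bound on $b_1$ persists in higher dimensions. Fine and Panov \cite{FP} showed
that in dimension six the Betti numbers are unbounded and the fundamental
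group is arbitrary. The index vanishes in dimensions $4k+2$, though, so
neither their examples, nor those of \cite{Ak,BK}, nor products of these say
anything about (\ref{bound}). As far as we know it has remained open, in
every dimension $4k\ge8$, whether the index of a symplectic Calabi--Yau
manifold is bounded, and whether it can be negative.

We show that both halves of (\ref{bound}) fail, and that no other bounds can
replace them. Write $E(d)$ for the simply connected relatively minimal
elliptic surface with a section and with $12d$ nodal fibres. It has signature
$-8d$, so $\Ah(E(d))=d$.

\begin{thm}\label{positive}
For every $d\ge1$ there is a simply connected symplectic Calabi--Yau
$12$-manifold $X_d$ which is oriented cobordant to $E(d)\times K3\times K3$.
In particular $\Ah(X_d)=4d$.
\end{thm}

\begin{thm}\label{negative}
There are symplectic Calabi--Yau $24$-manifolds of arbitrarily negative
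index.
\end{thm}

\noindent Multiplying by a $K3$ surface doubles the index, so both phenomena
persist in all higher dimensions divisible by four. The first theorem also
shows that the existence of Ricci-flat metrics does not extend from K\"ahler
to simply connected symplectic Calabi--Yau manifolds, even if the metric is
allowed to ignore the symplectic form.

\begin{cor}
For every even $n\ge6$ there are infinitely many simply connected symplectic
Calabi--Yau $2n$-manifolds which carry no Riemannian metric of non-negative
scalar curvature, and in particular no Ricci-flat metric.
\end{cor}

\begin{proof}
For such a metric every harmonic spinor is parallel, by the Lichnerowicz
formula \cite{LM}. The index is then at most $2^{n-1}$, the rank of the
half-spin bundle. But $X_d\times K3^{(n-6)/2}$ has index $2^{n/2-1}d$.
\end{proof}

\noindent Our starting point is a classical family of abelian surfaces with
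quaternionic multiplication, taken over a base with the reversed orientation.

\begin{lem}\label{shimura}
There is a closed oriented surface $\Sigma_0$ of genus $h\ge4$ with a flat
$\Sp(4,\Z)$-bundle $V_0$ of degree $2h-2$.
\end{lem}

\begin{proof}
Let $A$ be the quaternion algebra over $\Q$ with $i^2=-1$, $j^2=3$ and
$ij=-ji$. It is a division algebra, and $A\otimes\R\cong M_2(\R)$. The
elements $1,i,j$ and $e=(1+i+j+ij)/2$ span an order $\mathcal{O}$, whose
units of norm one form a cocompact lattice in $\SL_2(\R)$ \cite{Vo}. Choose a
torsion-free subgroup $\Gamma$ of finite index, so small that the surface
$\Sigma_0=\Gamma\backslash\SL_2(\R)/\SO(2)$ has genus $h\ge4$.

Put $\mu=3i+j$, so that $\mu^2=-6$, and let
$\langle x,y\rangle=\frac16\tr(\mu\bar xy)$, where $\tr$ is the reduced
trace. This form is alternating and invariant under left multiplication by
$\Gamma$. It equals the coefficient of $j$ minus the coefficient of $i$ in
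$\bar xy$, which gives
\[
\langle1,i\rangle=-1,\quad \langle1,j\rangle=\langle i,e\rangle=1,\quad
\langle1,e\rangle=\langle i,j\rangle=0,\quad \langle j,e\rangle=-2.
\]
The Pfaffian is $1$. So the action of $\Gamma$ on $\mathcal{O}$ defines a
flat $\Sp(4,\Z)$-bundle $V_0$.

Choose the isomorphism with $M_2(\R)$ so that $\mu=\sqrt6\,\vartheta$, with
$\vartheta$ a rotation through a right angle. Then
$\bar x=\vartheta x^T\vartheta^{-1}$ and
$\langle x,y\rangle=\tr(x^T\vartheta y)/\sqrt6$. Splitting a matrix into its
columns therefore splits $V_0$, as a symplectic vector bundle, into two
copies of $L=\Gamma\backslash\SL_2(\R)\times_{\SO(2)}\R^2$ with the same
orientation. The bundle $L$ is associated to a character of $\SO(2)$ of
weight $\pm1$, and $T\Sigma_0$ to one of weight $\pm2$. Hence
$\deg V_0=\pm(2h-2)$, and we orient $\Sigma_0$ to make the sign positive.
\end{proof}

\noindent One copy of $V_0$ exactly cancels $\chi(\Sigma_0)$, and a second
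copy leaves a surplus. The difficulty in Theorem \ref{positive} is that the
surplus comes from the holonomy, which a simply connected base cannot carry.
After setting up singular fibres and resolutions in the next two sections, we
overcome this in Section \ref{curves}: a \emph{bounded} number of singular
fibres suffices to give trivial holonomy to a full set of generating curves,
however large the genus. Section \ref{surgery} kills these curves by surgery,
and Section \ref{ball} proves Theorem \ref{negative}.

\section{Nodal fibres}

Let $\Lambda$ be a finite direct sum of unimodular symplectic lattices
$\Lambda_j$, of total rank $2r$, and let $G=\prod_j\Sp(\Lambda_j)$. A
\emph{twist} is the Picard--Lefschetz transvection $t_v\in G$ in a primitive
vector $v$ of one of the summands. Twists generate $G$. If $u,v\in\Lambda_j$
have $\langle u,v\rangle=\pm1$ then $(t_vt_u)^6=1$, so $t_v^{-1}$ is a
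product of twists. Hence every element of $G$ is a product of twists, with no
inverses needed.

A \emph{datum} consists of a closed connected oriented surface $\Sigma$,
finitely many disjoint \emph{critical discs} in it, and a flat bundle of
lattices with structure group $G$ over the complement $\Sigma^\times$ of
their interiors. We require that the holonomy around each critical disc be a
twist.

\begin{lem}\label{fibration}
The flat torus bundle over $\Sigma^\times$ extends to a closed manifold
$\pi\colon M\to\Sigma$ with one nodal fibre over each critical disc. The zero
section extends, the flat form extends to a closed two-form $\eta$, and the
involution given by $-1$ on $\Lambda_j$ extends to an involution $\iota_j$
preserving $\pi$ and $\eta$. For $C\gg0$ the form $\eta+C\pi^*\sigma$ is
symplectic, and
\begin{equation}\label{chern}
c_1(M)=\bigl(\chi(\Sigma)+\nu\bigr)\,[F]\ \in\ H^2(M;\R),
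\end{equation}
where $\nu$ is the degree of the vertical tangent bundle along the zero
section.
\end{lem}

\begin{proof}
Let $f\colon N\to\Delta$ be the restriction of a projective elliptic surface
with a section to a small closed disc about an irreducible nodal fibre. Let
$\iota_N$ be fibrewise multiplication by $-1$. In Weierstrass coordinates
this is $(x,y)\mapsto(x,-y)$, and its fixed locus is a smooth curve. Away from
the nodal fibre $N$ is a flat torus bundle whose holonomy is a twist; call
its flat form $\eta_0$. Choose an $\iota_N$-invariant K\"ahler form $\kappa$
on $N$ giving the fibres area one.

Over a collar of $\partial\Delta$, the form $\kappa-\eta_0$ is invariant and
has integral zero on the fibres. As $\iota_N$ acts by $-1$ on the first
cohomology of a fibre, the Wang sequence shows that $\kappa-\eta_0=d\beta$
there, and we may take $\beta$ invariant. Let $\rho$ be a function from the
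collar to $[0,1]$ which is $1$ near the inner edge and $0$ near the outer
edge. Then $\eta_0+d(\rho\beta)$ extends by $\kappa$ to a closed invariant
form $\eta_N$ on $N$. On each fibre over the collar it is a convex
combination of $\kappa$ and $\eta_0$, and so is positive. The form
$\eta_N+Cf^*\sigma$ is K\"ahler near the nodal fibre, and for $C\gg0$ it is
symplectic elsewhere by Thurston's argument \cite{Th}.

If a critical disc has holonomy $t_v$ with $v\in\Lambda_j$, complete $v$ to a
symplectic basis of $\Lambda_j$ and glue in $N\times T^{2r-2}$ with the
product form. On this piece $\iota_j$ acts by $\iota_N$ on $N$ and by $-1$ on
the remaining coordinates of $\Lambda_j$. The other involutions act on their
own torus factors. This constructs $M$, $\eta$ and the $\iota_j$.

For (\ref{chern}), let $\iota=\prod_j\iota_j$ and consider the Leray spectral
sequence of $\pi$ with real coefficients. The cohomology of a nodal fibre
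injects into that of a nearby smooth fibre. So $\iota$ acts by $-1$ on
$R^1\pi_*\R$, and a section of $R^2\pi_*\R$ is determined by its value at a
regular point. It follows that an $\iota$-invariant class in $H^2(M;\R)$
which vanishes on a smooth fibre is a multiple of $[F]$. This applies to
$c_1(M)$, and we find the multiple by evaluating on the zero section.
\end{proof}

\noindent Two data can be \emph{summed}: remove a small disc from each
$\Sigma^\times$ and glue the flat bundles along the new boundary circles. The
number $\nu$ is additive under this operation. A product of twists which
equals $1\in G$ defines a datum over the sphere. Summing with it inserts into
$\Sigma$ a disc which contains one critical disc for each letter, and whose
boundary has trivial holonomy. We call such a disc a \emph{block}. The word
$(t_vt_u)^{6d}$ defines the fibration $E(d)\times T^{2r-2}$ over the sphere
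\cite{GS}, so its block contributes $-d$ to $\nu$.

\section{Kummer resolutions}

Say that commuting symplectic involutions $\iota_1,\dots,\iota_k$ of $M$,
generating a group $H\cong(\Z/2)^k$, are of \emph{Kummer type} if each has a
fixed point and the following holds at every $x\in M$. The stabiliser of $x$
is generated by those $\iota_j$ which fix $x$; and $T_xM$ is the direct sum
of a subspace fixed by the stabiliser and, for each such $j$, a
four-dimensional subspace on which $\iota_j$ acts by $-1$ and the other
generators act trivially. The local product description in Lemma
\ref{fibration} shows that the involutions belonging to summands of rank four
are of Kummer type.

The singularities of $M/H$ are products of surface double points, and we can
resolve them by symplectic cutting \cite{Le}, as is done for more complicated
singularities in \cite{FP}.

\begin{lem}\label{resolve}
Let $M$ be a closed connected symplectic manifold with involutions of Kummer
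type. Then $M/H$ has a resolution $M^\sharp$ which is a closed symplectic
manifold. If $c_1(M)=0$ in real cohomology, the same is true of $M^\sharp$.
If $M$ is simply connected, so is $M^\sharp$.
\end{lem}

\begin{proof}
The fixed locus $Z$ of $\iota_1$ is an $H$-invariant symplectic submanifold
of codimension four. Give its normal bundle an $H$-invariant Hermitian
structure compatible with the symplectic form. By the equivariant
neighbourhood theorem, scalar multiplication defines a Hamiltonian circle
action near $Z$ which commutes with $H$, and in which $-1$ acts as $\iota_1$.
The circle $S^1/\{\pm1\}$ acts freely on a punctured neighbourhood of $Z$ in
$M/\iota_1$. Cutting at a small level gives a closed symplectic manifold
$M_1$, with an action of $H/\iota_1$. Smoothly, $M_1$ is the quotient by
$\iota_1$ of the complex blow-up of $M$ along $Z$. The exceptional divisor
$E$ is a $\PP^1$-bundle over $Z$, and its normal bundle has degree $-2$ on
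each fibre $\ell$.

Suppose $c_1(M)=0$ in real cohomology. The complement of $E$ has an open
subset of $M$ as a symplectic double cover, so $c_1(M_1)$ vanishes on it.
Thus $c_1(M_1)$ is a linear combination of the components of $E$. By
adjunction $c_1(M_1)\cdot\ell=2-2=0$, so all the coefficients are zero.

Suppose $M$ is simply connected. Then so is its blow-up, and the quotient of
a simply connected manifold by an involution with a fixed point is simply
connected \cite{Ar}.

Finally, at a point of $Z$ any other generator which fixes the point acts
trivially on the normal space to $Z$. It follows that
$\iota_2,\dots,\iota_k$ are of Kummer type on $M_1$, and we repeat the
construction with each in turn.
\end{proof}

\noindent The smooth manifold $M^\sharp$ is built by complex blow-ups and
quotients, using invariant compatible complex structures on the normal
bundles and invariant tubular neighbourhoods. These are unique up to homotopy
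and isotopy respectively, so in computing the diffeomorphism type of
$M^\sharp$ we may choose them as we please. For $T^4$ with the involution
$-1$ the result is the Kummer $K3$ surface.

\section{Curves with trivial holonomy}\label{curves}

In this section $\Lambda=\Lambda_1\oplus\Lambda_2$ with both summands of rank
four, so $G=\Sp(4,\Z)^2$. A \emph{standard system} on a surface of genus $g$
is the usual collection of $2g$ simple closed curves: they come in pairs, the
two curves of a pair meet transversely once, and different pairs are
disjoint. Such curves have connected complement, give a basis of $H_1$, and
normally generate $\pi_1$.

\begin{prop}\label{trivial}
For every $d\ge1$ there is a datum over a surface $\Sigma$ of some genus $g$,
a disc $D$ in the interior of $\Sigma^\times$, and simple closed curves
$\gamma_1,\dots,\gamma_{2g}$ in the interior of $\Sigma^\times\setminus D$,
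such that
\begin{enumerate}
\item[(i)] $\chi(\Sigma)+\nu=d$;
\item[(ii)] the holonomy around each $\gamma_i$ is trivial;
\item[(iii)] there is a standard system $c_1,\dots,c_{2g}$ in
$\Sigma\setminus D$ with each $\gamma_i$ isotopic to $c_i$ in
$\Sigma\setminus D$;
\item[(iv)] the datum contains a block $P$, disjoint from $D$, whose
vanishing cycles span $\Lambda$.
\end{enumerate}
\end{prop}

\noindent The $\gamma_i$ may cross one another any number of times, and the
isotopies in (iii) may pass over critical discs.

\begin{proof}
Consider the flat bundle $V_0\oplus V_0$ over the surface $\Sigma_0$ of Lemma
\ref{shimura}. Fix an oriented standard system on $\Sigma_0$, with holonomies
conjugate to $g_1,\dots,g_{2h}\in G$. We fix $2h+1$ blocks once and for all.

For the first, choose twists which generate $G$ and whose vectors span
$\Lambda$. Follow their product by a product of twists equal to its inverse,
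and call the resulting block $P$. Next, for $1\le k\le2h$, choose products of
twists $w_k=g_k^{-1}$ and $w_k'=g_k$, and let $Q_k$ be the block of the word
$w_kw_k'$. In the interior of $Q_k$ there is a disc $\Delta_k$ containing
just the critical discs of $w_k$, and the holonomy around $\partial\Delta_k$
is conjugate to $g_k^{-1}$. Let $\nu_0$ be the total contribution of
$P,Q_1,\dots,Q_{2h}$ to $\nu$.

Now sum $m$ copies of $(\Sigma_0,V_0\oplus V_0)$. Insert one copy of each of
the blocks above, and $e$ copies of the block $(t_vt_u)^6$ for some
$u,v\in\Lambda_1$. Do all this away from the standard curves, whose copies
then form a standard system on the resulting surface $\Sigma$ of genus
$g=mh$. Choose $D$ away from these curves and from the blocks. We have
\[
\chi(\Sigma)+\nu=(2-2mh)+4m(h-1)+\nu_0-e=(2h-4)m+2+\nu_0-e.
\]
Since $h>2$ and $\nu_0$ does not depend on $m$, we can choose $m\ge1$ and
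$e\ge0$ to make this equal to $d$. This gives (i) and (iv).

Let $c$ be one of the standard curves of $\Sigma$. Its holonomy is conjugate
to some $g_k$. We shall take $\gamma$ to be a band sum of $c$ with
$\partial\Delta_k$, along an embedded arc in $\Sigma^\times\setminus D$ whose
interior misses $c$ and $\Delta_k$. Any such band sum is a simple closed
curve isotopic to $c$ in $\Sigma\setminus D$. We leave $c$ on the side for
which the band sum runs around $\partial\Delta_k$ positively. Its holonomy is
then the product of the holonomy of $c$ with a conjugate of $g_k^{-1}$, the
conjugation being parallel transport along the arc. So it suffices to show
that this parallel transport can be any prescribed isomorphism of
$G$-structures between the two end fibres.

Let $S$ be the surface obtained from $\Sigma^\times\cup Q_k$ by removing the
interior of $D$ and cutting along $c$. It is connected, because $c$ does not
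separate. The holonomy around $\partial Q_k$ is trivial, so the flat bundle
on $S\setminus\mathrm{int}\,Q_k$ extends to a flat bundle on $S$. The
holonomy map $\pi_1(S)\to G$ of this extension is onto, because of the block
$P$.

Fix an embedded arc $\alpha_0$ in $S$ from the chosen side of $c$ to
$\partial Q_k$, meeting $Q_k$ only at its end. Pushing the disc $Q_k$ around
a loop $\lambda$ in $S$ gives a diffeomorphism of $S$ which is the identity
on $Q_k$ and near $\partial S$. It carries $\alpha_0$ to an embedded arc
$\alpha$ with the same endpoints, again meeting $Q_k$ only at its end, and
homotopic in $S$ to $\alpha_0$ followed by $\lambda$. As $\alpha$ avoids the
interior of $Q_k$, parallel transport along it is the same in the original
bundle as in the extension. By the choice of $\lambda$ it can therefore be
any isomorphism we like. Continue $\alpha$ by a fixed arc in
$Q_k\cap\Sigma^\times$ from $\partial Q_k$ to $\partial\Delta_k$. This is the
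required arc.

We do this for each $c$ separately. The same disc $\Delta_k$ serves for all
$m$ copies of the $k$-th curve, since we have not asked that the resulting
curves be disjoint.
\end{proof}

\section{Simply connected examples}\label{surgery}

Fix $d\ge1$ and a datum as in Proposition \ref{trivial}, and let
$Y\to\Sigma$ be its $T^8$-fibration. Let $B\to\Sigma$ be the $T^2$-fibration
for the lattice $\Lambda_0=\Z^2$ which is trivial outside $D$ and has the
block $(t_vt_u)^{6d}$ in $D$. So $B$ is the fibre sum of $\Sigma\times T^2$
with $E(d)$. It has signature $-8d$, the part $B|_D$ over $D$ is simply
connected, and $\pi_1(B)\cong\pi_1(\Sigma)$.

In the manner of Schoen \cite{Sc}, form the fibre product
$M=B\times_\Sigma Y$. This is the fibration of Lemma \ref{fibration} for the
lattice $\Lambda_0\oplus\Lambda_1\oplus\Lambda_2$. The new block lowers $\nu$
by $d$, so (\ref{chern}) and Proposition \ref{trivial}(i) give
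\begin{equation}\label{zero}
c_1(M)=0\ \in\ H^2(M;\R).
\end{equation}
Over $\Sigma\setminus D$ we have $M=Y\times T^2$, and over $D$ we have
$M=B|_D\times T^8$.

It remains to remove the fundamental group. We use Luttinger surgery
\cite{Lu,ADK}, multiplied by a symplectic fibre as in \cite{BK}. Surgeries of
this kind were used by Akhmedov \cite{Ak} to kill the fundamental group of
$K3\times T^2$, and on fibre sums of $\Sigma\times T^2$ with $E(d)$ they
appear in \cite{AO}.

Let $x,y\in\R/\Z$ be coordinates on the fibre of $B$ over
$\Sigma\setminus D$, where the symplectic form of $B$ is
$C\sigma+dx\wedge dy$. Choose distinct values $y_1,\dots,y_{2g}$. The tori
\[
T_i=\gamma_i\times\{y=y_i\}\subset B
\]
are Lagrangian, and they are disjoint however often the $\gamma_i$ cross.
Choose annuli $A_i\subset\Sigma^\times\setminus D$ about the $\gamma_i$, and
$\delta>0$ so small that the sets $U_i=A_i\times\{|y-y_i|\le\delta\}$ are
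disjoint and some level $y=y_0$ misses them all. Since $\gamma_i$ has trivial
holonomy, the part of $M$ lying over $U_i$ is the symplectic product
$U_i\times T^8$, with $\iota_1,\iota_2$ acting only on the second factor.

Luttinger surgery removes a tubular neighbourhood of $T_i$ from the interior
of $U_i$ and glues in a new copy of $T^2\times D^2$, over which the
symplectic form extends. We choose it so that the new meridian $\mu_i'$ is
the old meridian $\mu_i$ plus a push-off of $\gamma_i$. Doing this for every
$i$ turns $B$ into a manifold $B'$. Taking the product of each surgery with
$T^8$ turns $M$ into a symplectic manifold $M'$, with a projection to $B'$
and with involutions $\iota_1,\iota_2$ of Kummer type.

\begin{lem}\label{base}
$B'$ is simply connected.
\end{lem}

\begin{proof}
We claim that the meridians $\mu_i$ are null-homotopic in
$B\setminus\bigcup_iT_i$. The tori lie in different levels of $y$, so the
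isotopies of Proposition \ref{trivial}(iii) can be carried out
simultaneously, each near its own level. In proving the claim we may
therefore replace each $\gamma_i$ by $c_i$.

Let $c_i^*\subset\Sigma\setminus D$ be a parallel copy of the partner of
$c_i$, meeting $c_i$ once and missing the other standard curves. The torus
$c_i^*\times\{x=0\}$ meets $T_i$ transversely in one point and misses the
other $T_j$. So $\mu_i$ is conjugate to the commutator of two loops, one of
which is a circle $\{p\}\times\{x=0\}$ with $p$ off the standard curves. The
complement of the standard curves is connected, so this circle can be slid
into $B|_D$ without meeting any $T_j$. There it is null-homotopic, and the
claim follows.

Thus $\pi_1(B\setminus\bigcup_iT_i)\cong\pi_1(B)\cong\pi_1(\Sigma)$. Under
this isomorphism $\mu_i'$ is conjugate to $\gamma_i^{\pm1}$, and these
classes normally generate.
\end{proof}

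\begin{lem}\label{total}
$M'$ is simply connected, and $c_1(M')=0$ in real cohomology.
\end{lem}

\begin{proof}
The singular fibres of $M'\to B'$ fill out a subset of codimension two, whose
complement is a $T^8$-bundle with a section. So $\pi_1(M')$ is generated by
loops in a fibre and loops in the zero section. The zero section extends over
all of $B'$, so loops of the second kind are trivial by Lemma \ref{base}. The
surgeries miss the level $y=y_0$, so $M'$ contains a copy of $Y|_P$. In it
the vanishing cycles of $P$ bound discs, and they span the fundamental group
of the fibre. Hence $\pi_1(M')=1$.

Let $M^\circ$ be the complement in $M'$ of the $2g$ new copies of
$T^2\times D^2\times T^8$. It is also a subset of $M$, with the same
symplectic form, so $c_1(M')$ vanishes on it by (\ref{zero}). Consider the
exact sequence
\[
H^1(M^\circ;\R)\longrightarrow H^2(M',M^\circ;\R)\cong\R^{2g}
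\longrightarrow H^2(M';\R)\longrightarrow H^2(M^\circ;\R).
\]
The first map is evaluation on the new meridians $\mu_i'$. The projection
$M^\circ\to\Sigma$ takes these to a basis of $H_1(\Sigma;\R)$, so the first
map is onto. The last map is therefore injective, and $c_1(M')=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Let $X_d=(M')^\sharp$ be the resolution of
$M'/\langle\iota_1,\iota_2\rangle$. By Lemmas \ref{resolve} and \ref{total}
it is a closed simply connected symplectic $12$-manifold whose first Chern
class vanishes in real cohomology. Since $H^2(X_d;\Z)$ has no torsion,
$c_1(X_d)=0$ integrally.

To find its cobordism class, let $W\subset\Sigma\times T^2$ be the disjoint
union of $D\times T^2$ and the $U_i$. Then $B'$ is obtained from
$\Sigma\times T^2$ by replacing $W$ with a manifold $W'$ having the same
boundary, namely $B|_D$ together with the surgered $U_i$. In the same way
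$M'$ is obtained from $Y\times T^2$ by replacing $W\times T^8$ with
$W'\times T^8$, the involutions acting only on $T^8$. Choose the complex
structures and tubular neighbourhoods used in the resolutions to be products
on these pieces, and to agree on their common complement. We see that $X_d$
is obtained from a manifold diffeomorphic to $Y^\sharp\times T^2$ by
replacing $W\times K3\times K3$ with $W'\times K3\times K3$.

Cutting out one piece and gluing in another changes the oriented cobordism
class by that of the closed manifold formed from the two pieces. So
\[
[B']-[\Sigma\times T^2]=[W'\cup-W],\qquad
[X_d]-[Y^\sharp\times T^2]=[W'\cup-W]\cdot[K3]^2.
\]
Products with $T^2$ bound, and therefore $[X_d]=[B']\cdot[K3]^2$. By Novikov
additivity $\sign(B')=\sign(B)=-8d$. The signature determines the cobordism
class of an oriented four-manifold, so $[B']=[E(d)]$. Finally $\Ah$ is
multiplicative and $\Ah(K3)=2$, which gives $\Ah(X_d)=4d$.
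\end{proof}

\section{A ball quotient}\label{ball}

The index of $X_d$ is positive because $B$ has negative signature. To reverse
the sign we need a base of positive signature whose first Chern class can
still be cancelled by flat bundles pulled back from surfaces. One of
Hirzebruch's ball quotients \cite{Hi} has this property.

Let $Z$ be the blow-up of $\PP^2$ at four general points, with hyperplane
class $L$ and exceptional classes $E_1,\dots,E_4$. Its ten $(-1)$-curves form
a normal crossing divisor $R$ in the class $-2K_Z$. Hirzebruch's surface
$p\colon S\to Z$ is the branched cover associated to the homomorphism
\[
\pi_1(Z\setminus R)\longrightarrow H_1(Z\setminus R;\Z/5)\cong(\Z/5)^5.
\]
It is a smooth projective surface, ramified to order five over each component
of $R$, with $c_1^2=5625$ and $c_2=1875$. Its signature is thus $625$.

\begin{lem}\label{canonical}
Let $C$ be the Fermat quintic curve. There are non-constant holomorphic maps
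$\phi_1,\dots,\phi_5\colon S\to C$ with
$K_S=\frac34\sum_i\phi_i^*K_C$ in $H^2(S;\R)$.
\end{lem}

\begin{proof}
The surface $Z$ has five conic fibrations $Z\to\PP^1$. Their fibre classes
are $f_i=L-E_i$ for $i\le4$ and $f_5=2L-\sum_iE_i$, so $\sum_if_i=-2K_Z$.
Each fibration has three singular fibres, all contained in $R$. The curve $C$
is the maximal abelian cover of $\PP^1$ of exponent five branched over three
points; it has degree $25$ and genus six. Over $Z\setminus R$ each conic
fibration therefore lifts to a map from $S$ to $C$, and the lift extends to
all of $S$ by the Riemann extension theorem. Call it $\phi_i$. Since $K_C$
has degree ten, $\phi_i^*K_C=\frac{10}{25}\,p^*f_i$. On the other hand
\[
K_S=p^*\bigl(K_Z+\tfrac45R\bigr)=-\tfrac35\,p^*K_Z
=\tfrac3{10}\sum_ip^*f_i,
\]
and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
Take $h$ as in Lemma \ref{shimura}, and a connected unramified cover
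$\widehat C\to C$ of degree $4(h-1)$. It has genus $20h-19$, which exceeds
$15h$ because $h\ge4$. So $\widehat C$ is diffeomorphic to the sum of fifteen
copies of $\Sigma_0$ and one further surface. Using $V_0$ on each of the
former and the trivial bundle on the latter, we obtain a flat
$\Sp(4,\Z)$-bundle $V$ on $\widehat C$ with
\[
\deg V=30(h-1)=\tfrac34\deg K_{\widehat C}.
\]
Choose a finite connected unramified cover $\widehat S\to S$ on which all the
$\phi_i$ lift to maps $\psi_i\colon\widehat S\to\widehat C$. By Lemma
\ref{canonical},
\[
c_1(\widehat S)+\sum_{i=1}^5\psi_i^*c_1(V)=0\ \in\ H^2(\widehat S;\R).
\]
Let $M\to\widehat S$ be the flat $T^{20}$-bundle of $\bigoplus_i\psi_i^*V$,
with the sum of the flat form and a K\"ahler form pulled back from
$\widehat S$. Then $c_1(M)=0$ in real cohomology, and the five involutions
given by $-1$ on the summands are of Kummer type. Lemma \ref{resolve} gives a
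closed symplectic $24$-manifold $X=M^\sharp$ with torsion first Chern class.

Let $K\to\widehat C$ be the bundle of Kummer surfaces obtained from the torus
bundle of $V$, and let $\tau$ be its vertical tangent bundle. Make the
choices in the resolution on $\widehat C$ and pull them back. Then $X$ is
diffeomorphic to the fibre product over $\widehat S$ of the five bundles
$\psi_i^*K$. The class $\Ah(\tau)$ has no component in degree six, so its
integral along the fibres of $K$ is the constant $\Ah(K3)=2$. Integrating
first along the fibres of $X\to\widehat S$, we find
\[
\Ah(X)=2^5\,\Ah(\widehat S)=-4\sign(\widehat S)<0.
\]

A torsion class in $H^2(X;\Z)$ is the Chern class of a flat line bundle with
finite holonomy, so $c_1$ vanishes integrally on a finite connected cover of
$X$. Moreover $b_1(X)\ge b_1(\widehat S)>0$, so this cover has further
connected covers of every degree. They are symplectic Calabi--Yau manifolds,
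and the index is multiplied by the degree.
\end{proof}

\noindent Two cases are not settled here. The manifolds of Theorem
\ref{negative} have infinite fundamental group, and our method of removing it
needs the Lagrangian tori of an elliptic surface. We also say nothing about
dimension eight. There our construction has room for only one $K3$ factor,
and the Milnor--Wood inequality allows a flat $\Sp(4,\Z)$-bundle to cancel
the Euler characteristic of a hyperbolic base, but never to exceed it.

\begin{ques}
Does every symplectic Calabi--Yau $8$-manifold satisfy $0\le\Ah\le4$? Can a
simply connected symplectic Calabi--Yau manifold, of any dimension, have
negative index?
\end{ques}

\end{document}
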